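# The structure of unitary braided tensor categories and the values of the Jones index in conformal field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Doplicher–Roberts theorem to braid statistics. Every finitely generated unitary braided tensor category is obtained by taking the fixed points of a compact Lie group acting on a full tensor subcategory of a product (unitary modular category) ⊠ (pointed category). It follows that finite statistical dimensions are cyclotomic integers, with no rationality assumption. The set Σ of dimensions of simple objects is closed and well ordered, of order type $\omega^\omega$, and its set of accumulation points is exactly $\bigcup_{n\ge2}n\Sigma$. We also prove that every finite index inclusion of local conformal nets has finite depth, with a bound depending only on the index. Hence only finitely many index values of conformal subnets lie below any given bound.

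## 1. Introduction

The index of a subfactor can be any number $\ge4$ [Jo]. In conformal field theory the index occurs in two ways: as the index of a subnet $\mathcal A\subset\mathcal B$, and as the square of the statistical dimension of a sector [Lo1]. Carpi, Kawahigashi and Longo [CKL] began the study of the possible values in the first case and compared them with the second. In both cases locality forbids some small values that are allowed for general subfactors. We show that it quantizes the index on the whole half-line, and we determine the structure responsible for this.

A *unitary braided category* (UBC) is a C\*-tensor category with simple unit, direct sums, subobjects, conjugates and a unitary braiding. It may have infinitely many simple objects. The covariant finite index sectors of a local Möbius covariant net form a UBC [FRS, GL].

We use the following terms.

- $\langle S\rangle$ is the full subcategory generated by $S$ under products, conjugates, sums and subobjects. A UBC is *finitely generated* if it equals $\langle S\rangle$ for some object $S$.
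- A category is *fusion* if it has finitely many simple objects up to isomorphism. An object $X$ has *finite depth* if $\langle X\otimes\bar X\rangle$ is fusion.
- $\mathcal C_{\rm ad}$ is the subcategory generated by all $V\otimes\bar V$ with $V$ simple.
- An object is *transparent* if its double braiding with every object is the identity. A fusion UBC is *modular* if $\mathbf 1$ is its only transparent simple object.
- For a bicharacter $\beta:\mathbb Z^r\times\mathbb Z^r\to\mathbb T$, $\mathcal P_\beta$ is the UBC of finite-dimensional $\mathbb Z^r$-graded Hilbert spaces, braided by $\beta$ times the flip. Its simple objects $\delta_x$, $x\in\mathbb Z^r$, are invertible.

### What was known

*Structure.* Symmetric UBCs are representation categories of compact groups, up to a sign rule [DR]. Müger [Mü1] showed how to remove the transparent objects of twist 1 from any UBC. Every UBC is amenable [LRo, NY1]. To our knowledge, no general finiteness theorem was available for the category that remains after Müger's construction.

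*Sectors.* Fröhlich and Kerler [FK] studied generators of dimension at most 2. Longo [Lo2] and Rehren [Re] showed that only four index values between 4 and 6 are possible. Dimensions in *fusion* categories are cyclotomic integers [ENO], and those in $(2,76/33)$ are known [CMS]. These last two results do not cover sectors of infinite depth.

*Subnets.* By [CKL], the index values up to $3+\sqrt3$ are $1,2,3,\frac{5+\sqrt5}2,4,3+\sqrt3$. Bischoff [Bi] showed that finite index subnets are fixed points of finite hypergroups. For completely rational nets finite depth follows from [KLM], but this gives no bound in terms of the index. We know of no earlier proof that the index values are discrete, even in that case.

### Results

Let $\mathcal C$ be a UBC and let $\mathcal E\simeq\operatorname{Rep}G$ be its subcategory of transparent objects of twist 1. Müger's crossed product, or de-equivariantization, $\mathcal D=\mathcal C\rtimes\mathcal E$ is a UBC on which the compact group $G$ acts with fixed point category $\mathcal C$.

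**Theorem A.** *Let $\mathcal C$ be a finitely generated UBC, with $G$ and $\mathcal D$ as above.*

1. *$\mathcal D_{\rm ad}$ is a fusion category.*
2. *There are a unitary modular category $\mathcal M$, a bicharacter $\beta$ on some $\mathbb Z^r$, and a fully faithful braided unitary tensor functor $\mathcal D\to\mathcal M\boxtimes\mathcal P_\beta$.*
3. *$G$ is a compact Lie group.*

Thus compact gauge groups and abelian anyons are the only sources of non-rationality in a finitely generated UBC.

Let $\Sigma\subset[1,\infty)$ be the set of dimensions of simple objects of all UBCs.

**Theorem B.**

1. *Every element of $\Sigma$ is the dimension of a simple object of a unitary modular category. In particular it is a cyclotomic integer.*
2. *$\Sigma$ is closed, and its set of accumulation points is $\Sigma'=\bigcup_{n\ge2}n\Sigma$.*
3. *$\Sigma$ is well ordered, of order type $\omega^\omega$.*
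4. *A simple object whose dimension is not in $\Sigma'$ has finite depth.*

Parts 2 and 3 appear to be new even for modular categories. The smallest accumulation points are $2,\ 2\sqrt2,\ 3,\ 1+\sqrt5$. So for each $\varepsilon>0$, the irreducible sectors of all conformal nets have only finitely many index values in $[4,8-\varepsilon]$. Every irreducible sector of index less than 8 and different from 4 has finite depth.

For subnets there are no accumulation points at all.

**Theorem C.** *Let $\mathcal A\subset\mathcal B$ be an inclusion of local Möbius covariant nets on $S^1$, of finite index $\mu$.*

1. *The subfactor $\mathcal A(I)\subset\mathcal B(I)$ has finite depth, at most $2\lfloor\mu\rfloor+1$.*
2. *For each $M$, only finitely many principal graphs, and only finitely many index values, occur with $\mu\le M$.*
3. *$\mu$ is a cyclotomic integer, and all its Galois conjugates are real and $\ge1$.*
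4. *The values $\mu\le 21/4$ that occur are exactly $1,2,3,\frac{5+\sqrt5}2,4,3+\sqrt3,5$.*

Only part 4 uses the classification of small index subfactors.

The main step towards Theorem A is a spectral gap (Proposition 3.2), obtained by computing one operator with the braiding and again with the reverse braiding. We play this gap against amenability. This follows the familiar principle that amenability and property (T) together force finiteness; see [PV, NY1] for these notions in tensor categories. Theorem C rests on an independent pigeonhole argument (Theorem 6.1).

## 2. Conventions and quoted results

Categories are taken strict. We write $XY$ for $X\otimes Y$, and $V\prec X$ if $V$ is a summand of $X$. $\operatorname{Irr}\mathcal C$ is a set of representatives of the simple objects. The morphisms $R_X:\mathbf 1\to\bar XX$ and $\bar R_X:\mathbf 1\to X\bar X$ are standard solutions of the conjugate equations, so $\|R_X\|^2=\|\bar R_X\|^2=d(X)$. They define a faithful normalized trace $\operatorname{tr}_X$ and normalized partial traces [LRo].

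The braiding is $c_{X,Y}:XY\to YX$. The twist $\theta_X=d(X)(\mathrm{id}\otimes\operatorname{tr}_X)(c_{X,X})$ is a natural unitary, and $\theta_{XY}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y)$ [Mü1, §2].

For nonzero $X,Y$ put
$$s(X,Y)=\operatorname{tr}_{XY}(c_{Y,X}c_{X,Y})=s(Y,X).$$
The double braiding is unitary and the trace is faithful. Hence $\operatorname{Re}s(X,Y)\le1$, with equality if and only if $c_{Y,X}c_{X,Y}=1$. In that case we say that $Y$ *centralizes* $X$, and $Y$ then centralizes all of $\langle X\rangle$.

For simple $Y$ we have the standard identities (see [Mü3, §2])
$$(\mathrm{id}_Y\otimes\operatorname{tr}_X)(c_{X,Y}c_{Y,X})=s(X,Y)1_Y,\tag{2.1}$$
$$s(XX',Y)=s(X,Y)s(X',Y),\qquad s(\bar X,Y)=\overline{s(X,Y)}.\tag{2.2}$$
The map $\chi_Y:X\mapsto d(X)s(X,Y)$ is a character of the fusion ring.

**Amenability.** Let $\Gamma_X$ be multiplication by $X$ on $\ell^2(\operatorname{Irr}\mathcal C)$. A *dimension function* is a character $d'$ of the fusion ring that is positive on simple objects and invariant under conjugation. Every dimension function satisfies $\|\Gamma_X\|\le d'(X)$ [NY2, §1.1]. In a UBC,
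$$\|\Gamma_X\|=d(X)\tag{2.3}$$
by [LRo, §5] or [NY1, Theorem 3.5].

**Crossed products** ([DR], [Mü1, §§3–4]). Let $\mathcal S\subset\mathcal C$ be a full tensor subcategory, closed under conjugates, sums and subobjects, whose objects are transparent and have twist 1. Then $\mathcal S\simeq\operatorname{Rep}G$ for a compact group $G$. Write $V_E$ for the representation corresponding to $E\in\mathcal S$.

There are a UBC $\mathcal C\rtimes\mathcal S$ and a braided unitary tensor functor $F:\mathcal C\to\mathcal C\rtimes\mathcal S$ with
$$\operatorname{Hom}(FX,FY)=\bigoplus_{E\in\operatorname{Irr}\mathcal S}\operatorname{Hom}_{\mathcal C}(EX,Y)\otimes V_E.\tag{2.4}$$
The objects of $\mathcal C\rtimes\mathcal S$ are the pairs $(X,p)$, with $p$ a projection in $\operatorname{End}(FX)$. For $E\in\mathcal S$, the object $FE$ is a multiple of $\mathbf 1$. The group $G$ acts by braided unitary tensor automorphisms fixing $F(\mathcal C)$. It acts on (2.4) through the spaces $V_E$, so the fixed morphisms are those of $\mathcal C$.

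**Lemma 2.1.** *$F$ preserves dimensions, partial traces and twists. If $X$ is simple, all simple summands of $FX$ have the same dimension.*

*Proof.* $F$ maps solutions of the conjugate equations to solutions, so $d(FX)\le d(X)$. Since $d\circ F$ is a dimension function, (2.3) gives the reverse inequality. Thus $F$ preserves standard solutions, which proves the first claim.

If $X$ is simple, then $\operatorname{End}(FX)^G=\mathbb C$. So $G$ permutes the minimal central projections of $\operatorname{End}(FX)$ transitively. Automorphisms preserve dimensions, and the second claim follows. ∎

We will use the following observation twice:
$$\text{if }V,Y\text{ are simple, }Y\text{ is transparent and }Y\prec V\bar V,\text{ then }\theta_Y=1.\tag{2.5}$$
Indeed $V\prec YV$ by Frobenius reciprocity, and $\theta_{YV}$ is the scalar $\theta_Y\theta_V$.

## 3. A spectral gap from the braiding

Let $\mathcal C$ be a UBC. For an object $Y$, let $H(Y)$ be the Hilbert space
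$$H(Y)=\bigoplus_{W\in\operatorname{Irr}\mathcal C}\operatorname{Hom}(W,YW),$$
where each summand has the inner product $\langle f,g\rangle1_W=g^*f$. These are the multiplicity spaces of the regular object $\bigoplus_WW\bar W$ studied in [NY1]. In particular $H(\mathbf 1)=\ell^2(\operatorname{Irr}\mathcal C)$, with orthonormal basis $e_W=1_W$.

Let $V$ be any object and $f:V\to YV$. Choose isometries $u_k:W_k\to V$ with $W_k\in\operatorname{Irr}\mathcal C$ and $\sum u_ku_k^*=1$, and set
$$[f]=\sum_k(1_Y\otimes u_k^*)fu_k\in H(Y).$$
This is a trace over the multiplicity spaces $\operatorname{Hom}(W,V)$, so it does not depend on the choice of the $u_k$. Consequently
$$[f]=\sum_k[(1_Y\otimes v_k^*)fv_k]\tag{3.1}$$
for any isometries $v_k:V_k\to V$ with $\sum v_kv_k^*=1$. In particular $[f]$ is invariant under unitary conjugation in $V$.

For a morphism $t:Y\to Y'$ and a nonzero object $X$, define
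$$\begin{aligned}
t_\#[f]&=[(t\otimes1_V)f]&&\in H(Y'),\\
P_X[f]&=d(X)^{-1}[f\otimes1_X]&&\in H(Y),\\
J_X[f]&=d(X)^{-1/2}\big[(1_{XY}\otimes R_X\otimes1_V)(1_X\otimes f)\big]&&\in H(XY\bar X).
\end{aligned}$$
The morphism in the last line goes from $XV$ to $(XY\bar X)(XV)$. For simple $V$ these formulas define linear maps on finitely supported vectors. By (3.1), the formulas then hold for every $V$. It follows at once that
$$P_St_\#=t_\#P_S,\qquad P_SJ_X=J_XP_S.\tag{3.2}$$
The assignment $t\mapsto t_\#$ is a linear \*-functor, and $\|t_\#\|\le\|t\|$. On $H(\mathbf 1)$ we have $P_X=\Gamma_X/d(X)$. These operators commute, and $P_X^*=P_{\bar X}$.

**Lemma 3.1.** *$J_X$ is an isometry.*

*Proof.* Let $V,W\in\operatorname{Irr}\mathcal C$. For $u:V\to XW$ put
$$\tilde u=(1_{\bar X}\otimes u^*)(R_X\otimes1_W):W\to\bar XV.$$
For $f:W\to YW$, the $V$-component of $J_Xf$ is
$$d(X)^{-1/2}\sum_u(1_{XY}\otimes\tilde u)(1_X\otimes f)u,$$
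where $u$ runs over an orthonormal basis of $\operatorname{Hom}(V,XW)$.

Let $g:W'\to YW'$, and let $v$ belong to the corresponding basis of $\operatorname{Hom}(V,XW')$. Then $\tilde v^*\tilde u\in\operatorname{Hom}(W,W')$ vanishes if $W\ne W'$, so in that case $J_Xf\perp J_Xg$. If $W=W'$, taking the trace gives $\tilde v^*\tilde u=\delta_{u,v}\,d(V)/d(W)$. Therefore
$$\langle J_Xf,J_Xg\rangle=\sum_V\frac{\dim\operatorname{Hom}(V,XW)\,d(V)}{d(X)d(W)}\,\langle f,g\rangle=\langle f,g\rangle.\qquad∎$$

**Proposition 3.2.** *$P_X$ is a contraction on every $H(Y)$. If $Y$ is simple, then*
$$\|P_X\|_{H(Y)}^2\le\frac{1+\operatorname{Re}s(X,Y)}2.$$
*In particular, $\|P_X\|_{H(Y)}<1$ unless $Y$ centralizes $X$.*

*Proof.* Let $c^+_{X,Y}=c_{X,Y}$ and $c^-_{X,Y}=c_{Y,X}^*$. Both are unitary braidings. Define isometries
$$t_\pm=d(X)^{-1/2}\big((c^\pm_{X,Y})^*\otimes1_{\bar X}\big)(1_Y\otimes\bar R_X):Y\to XY\bar X.$$
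For $f:V\to YV$, the conjugate equations give
$$(t_\pm^*)_\#J_X[f]=d(X)^{-1}\big[(c^\pm_{X,Y}\otimes1_V)(1_X\otimes f)\big].$$
By naturality and the hexagon identity,
$$(c^\pm_{X,Y}\otimes1_V)(1_X\otimes f)=\big(1_Y\otimes(c^\pm_{X,V})^*\big)(f\otimes1_X)\,c^\pm_{X,V}.$$
By (3.1), the right side has class $[f\otimes1_X]$. So for *both* signs
$$P_X=(t_\pm^*)_\#J_X.\tag{3.3}$$
This shows that $P_X$ is a contraction. Averaging the two formulas gives $\|P_X\|\le\frac12\|t_++t_-\|$.

If $Y$ is simple, then $t_+^*t_-=s(X,Y)1_Y$ by (2.1). Hence $\|t_++t_-\|^2=2+2\operatorname{Re}s(X,Y)$. ∎

**Theorem 3.3.** *Let $\mathcal C$ be a UBC generated by simple objects $X_1,\dots,X_k$. Suppose that $\mathbf 1$ is the only transparent simple summand of each $X_i\bar X_i$. Then $\mathcal C_{\rm ad}$ is a fusion category.*

*Proof.* Put $S=\bigoplus_i(X_i\oplus\bar X_i)$. There are finitely many simple $Y\ne\mathbf 1$ that occur in some $X_i\bar X_i$, and none of them centralizes $S$. By Proposition 3.2 there is $\rho\in(0,1)$ with $\|P_S\|_{H(Y)}\le\rho$ for all these $Y$. Fix $\rho'\in(\rho,1)$.

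On $H(\mathbf 1)$ the operator $P_S$ is self-adjoint, and it has norm 1 by (2.3). So there is a unit vector $\eta$ in its spectral subspace for $\{|\lambda|\ge\rho'\}$. For each $n$ we can write $\eta=P_S^n\eta_n$ with $\|\eta_n\|\le(\rho')^{-n}$.

Let $X=X_i$, and let $v:Y\to X\bar X$ be an isometry with $Y\neq\mathbf 1$ simple. By (3.2),
$$\|(v^*)_\#J_X\eta\|=\|P_S^n(v^*)_\#J_X\eta_n\|\le(\rho/\rho')^n\longrightarrow0.$$
Thus $J_X\eta$ is supported on the summand $\mathbf 1$ of $X\bar X$. This summand has multiplicity one and is given by $v_0=d(X)^{-1/2}\bar R_X$. By Lemma 3.1, and by (3.3) for $Y=\mathbf 1$,
$$1=\|J_X\eta\|=\|(v_0^*)_\#J_X\eta\|=\|P_X\eta\|.$$
Since $P_X$ is a contraction, $P_{X\bar X}\eta=P_X^*P_X\eta=\eta$.

Put $T=X_1\bar X_1\cdots X_k\bar X_k$, so that $P_{T^n}\eta=\eta$ for all $n$. Every simple $V$ is a summand of a word in the $X_i$ and $\bar X_i$. The fusion rules are commutative, so $V\bar V\prec T^n$ for some $n$. Hence every simple object of $\mathcal C_{\rm ad}$ occurs in some $T^n$.

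The operator $P_{T^n}$ is a convex combination, with positive coefficients, of the contractions $P_Y$ for simple $Y\prec T^n$. By strict convexity of Hilbert space,
$$P_Y\eta=\eta\qquad\text{for all }Y\in\operatorname{Irr}\mathcal C_{\rm ad}.$$

Choose $W$ with $\langle\eta,e_W\rangle\ne0$ and put $\zeta=P_W^*\eta$. Then $\zeta$ is fixed by the same operators $P_Y$, and $\langle\zeta,e_{\mathbf 1}\rangle=\langle\eta,e_W\rangle/d(W)\ne0$. For $Y\in\operatorname{Irr}\mathcal C_{\rm ad}$,
$$\langle\zeta,e_Y\rangle=d(Y)\langle\zeta,P_Ye_{\mathbf 1}\rangle=d(Y)\langle\zeta,e_{\mathbf 1}\rangle.$$
Since $\zeta\in\ell^2$ and $d(Y)\ge1$, there are only finitely many such $Y$. ∎

## 4. Proof of Theorem A

Write $\mathcal C=\langle S\rangle$ with $S\cong\bar S$ and $\mathbf 1\prec S$. Let $F:\mathcal C\to\mathcal D=\mathcal C\rtimes\mathcal E$ be the canonical functor. The simple summands of $FS$ generate $\mathcal D$.

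### Step 1. The adjoint subcategory is finite

We claim:

**(∗)** *For simple $V\in\mathcal D$, the only transparent simple summand of $V\bar V$ is $\mathbf 1$.*

Let $Y$ be such a summand, and choose a simple $X\in\mathcal C$ with $Y\prec FX$. By (2.5) and Lemma 2.1, $\theta_X=\theta_Y=1$.

For nonzero $Z\in\mathcal C$, apply $F$ to the identity $(\mathrm{id}_X\otimes\operatorname{tr}_Z)(c_{Z,X}c_{X,Z})=s(Z,X)1_X$ and restrict to $Y$. This gives $s(Z,X)=s(FZ,Y)=1$. Hence $X\in\mathcal E$. So $FX$ is a multiple of $\mathbf 1$, and $Y\cong\mathbf 1$.

This proves (∗). Theorem 3.3 now gives part 1.

### Step 2. There are enough invertible objects

Call simple objects $V,W\in\mathcal D$ equivalent if $V\prec WY$ for some $Y\in\mathcal D_{\rm ad}$. The classes form the universal grading group $U$ of $\mathcal D$ [EGNO, §§3.6, 4.14]. It is a finitely generated abelian group. By Step 1, each degree contains finitely many simple objects.

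**Lemma 4.1.** *Every $g\in U$ has a positive multiple that is the degree of an invertible object.*

*Proof.* For nonzero $Z\in\mathcal D$ put
$$\lambda(Z)=\sum_{Y\in\operatorname{Irr}\mathcal D_{\rm ad}}d(Y)^2s(Y,Z).$$
For each $k\ge1$ choose a simple $Z_k$ of degree $kg$. The fusion ring of $\mathcal D_{\rm ad}$ has finitely many characters. So there are $k<l$ such that $\chi_{Z_k}$ and $\chi_{Z_l}$ agree on it. By (2.2),
$$\lambda(Z_l\bar Z_k)=\sum_Yd(Y)^2|s(Y,Z_k)|^2\ge1.$$
The function $Z\mapsto d(Z)\lambda(Z)$ is additive. So some simple $V\prec Z_l\bar Z_k$ has $\lambda(V)\ne0$.

We have $\lambda(V)=\chi_V(\Omega)$, where $\Omega=\sum_Yd(Y)Y$ is the regular element of the fusion ring of $\mathcal D_{\rm ad}$. Since $Y\Omega=d(Y)\Omega$, it follows that $\chi_V(Y)=d(Y)$ for all $Y\in\mathcal D_{\rm ad}$. That is, $V$ centralizes $\mathcal D_{\rm ad}$.

For every simple $X\in\mathcal D$, (2.2) now gives
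$$s(V\bar V,X)=|s(V,X)|^2=s(X\bar X,V)=1.$$
Thus $V\bar V$ is transparent, and $V\bar V\cong\mathbf 1$ by (∗). So $V$ is invertible, of degree $(l-k)g$. ∎

### Step 3. The embedding

Write $U=\mathbb Z^r\oplus U_{\rm tor}$, and let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\mathbb Z^r$. By Lemma 4.1 there are $N\ge1$ and invertible objects $I_i$ of degree $N\epsilon_i$.

For simple $X$ the object $I_iX$ is simple, so the double braiding of $I_i$ and $X$ is the scalar $s(I_i,X)$. By the hexagon identities, these scalars define a character $b_i$ of $U$. After replacing each $I_i$ by its $|U_{\rm tor}|$-th power, and changing $N$ accordingly, we may assume that $b_i$ is trivial on $U_{\rm tor}$. From now on "degree" means the component in $\mathbb Z^r$.

The numbers $m_{ij}=s(I_i,I_j)=b_i(\epsilon_j)^N$ are symmetric in $i$ and $j$. Choose a symmetric bicharacter $\beta$ with $\beta(\epsilon_i,\epsilon_j)^{2N^2}=m_{ij}$. Put $K_i=I_i^{2N}$, of degree $\kappa_i=2N^2\epsilon_i$. For simple $X$ of degree $x$,
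$$s(K_i,X)=\prod_jm_{ij}^{2x_j}=\beta(\kappa_i,x)\beta(x,\kappa_i).$$
Since $c_{I_i,I_i}$ is a scalar with square $m_{ii}$, we also have
$$c_{K_i,K_i}=m_{ii}^{2N^2}=\beta(\kappa_i,\kappa_i).$$

Let $\tilde{\mathcal D}$ be the tensor category $\mathcal D$ with the unitary braiding $\beta(x,y)^{-1}c_{X,Y}$, for $X,Y$ homogeneous of degrees $x,y$. The last two displays say that in $\tilde{\mathcal D}$ each $K_i$ is transparent and has twist 1.

Let $\mathcal S$ be the subcategory generated by the $K_i$. Its simple objects are $K^n=K_1^{n_1}\cdots K_r^{n_r}$ for $n\in\mathbb Z^r$, where $K_i^{-1}=\bar K_i$. The degree of $K^n$ is $2N^2n$. Form the crossed product
$$Q:\tilde{\mathcal D}\to\mathcal F=\tilde{\mathcal D}\rtimes\mathcal S.$$

Let $W_1=\mathbf 1,W_2,\dots,W_p$ be the finitely many simple objects of $\mathcal D$ with degree in $[0,2N^2)^r$. Every simple object of $\mathcal D$ is isomorphic to exactly one $K^nW_a$. Since $Q(K^n)\cong\mathbf 1$, every simple object of $\mathcal F$ is a summand of some $Q(W_a)$. So $\mathcal F$ is a fusion UBC.

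For $X\in\mathcal D$ with homogeneous components $X_x$, define
$$\Phi(X)=\bigoplus_{x\in\mathbb Z^r}Q(X_x)\boxtimes\delta_x\in\mathcal F\boxtimes\mathcal P_\beta.$$
This is a unitary tensor functor. It is braided for the original braiding of $\mathcal D$, because the factors $\beta^{-1}$ and $\beta$ cancel.

It is also fully faithful. For homogeneous $X,Y$ of different degrees, both morphism spaces vanish. For $X,Y$ of the same degree, only $E=K^0$ contributes to (2.4).

Finally, the braiding of $\mathcal F$ embeds it fully faithfully in its Drinfeld center $\mathcal M$, which is a unitary modular category [Mü2]. This proves part 2.

### Step 4. $G$ is a Lie group

Fix the following finite list of data in $\mathcal D$:

- the objects $K_i$, $\bar K_i$ and $W_a$;
- unitaries $K_i\bar K_i\cong\mathbf 1$;
- isometries decomposing $FS$ and each $W_aW_b$ into objects of the form $K^nW_c$.

These data are specified by finitely many elements of finitely many spaces (2.4). The direct sum of those spaces is a continuous finite-dimensional representation $\pi$ of $G$.

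Let $g\in\ker\pi$. It fixes the listed data, and it fixes the braiding between fixed objects. By induction on $m$, each $F(S^m)$ decomposes into objects $K^nW_a$ by means of $g$-fixed isometries. These objects are simple and pairwise non-isomorphic, and one of them is $\mathbf 1$. Hence $\operatorname{Hom}(\mathbf 1,F(S^m))$ is spanned by $g$-fixed isometries.

Every $E\in\operatorname{Irr}\mathcal E$ occurs in some $S^m$. So by (2.4), $g$ acts trivially on every $V_E$, and $g=1$. Thus $\pi$ is faithful and $G$ is a Lie group. This completes the proof of Theorem A. ∎

**Corollary 4.2.** *Let $\mathcal C$ be a finitely generated UBC.*

1. *If $\mathbf 1$ is its only transparent simple object and it has finitely many invertible objects, then $\mathcal C$ is modular.*
2. *$\mathcal C$ is fusion if and only if it has finitely many simple objects of integer dimension.*

*Proof.* In part 1 we have $\mathcal D=\mathcal C$ and $r=0$, so the $W_a$ are all the simple objects.

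For part 2, suppose that finitely many simple objects have integer dimension. Then $\mathcal E$ is fusion. By Lemma 2.1, a simple $X$ with $K^n\prec FX$ has integer dimension. Each $FX$ has finitely many summands, so $r=0$ and $\mathcal D$ is fusion.

If $X,Y$ are simple and $FX,FY$ share a summand, then $Y\prec EX$ for some $E\in\operatorname{Irr}\mathcal E$, by (2.4). So each simple object of $\mathcal D$ occurs in $FX$ for only finitely many simple $X$. Hence $\mathcal C$ is fusion. The converse is trivial. ∎

## 5. Proof of Theorem B

### Algebraicity

Let $X$ be a simple object of a UBC, and apply Theorem A to $\mathcal C=\langle X\rangle$. By Lemma 2.1, $FX$ is a sum of $n$ simple objects of a common dimension $y$, so
$$d(X)=ny.\tag{5.1}$$
By Theorem A(2), $y$ is the dimension of a simple object of a unitary modular category $\mathcal M$. The symmetric group $S_{n+1}$ has an irreducible representation of dimension $n$. So $ny$ is the dimension of a simple object of the unitary modular category $Z(\operatorname{Rep}S_{n+1})\boxtimes\mathcal M$. Dimensions in fusion categories are cyclotomic integers [ENO, §8]. This proves part 1.

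**Lemma 5.1.** *If $X$ is simple and $d(X)\notin\bigcup_{n\ge2}n\Sigma$, then $X$ has finite depth.*

*Proof.* In (5.1) we must have $n=1$, so $\operatorname{End}(FX)=\mathbb C$. Let $Y\prec X\bar X$ be simple and transparent in $\langle X\rangle$. Then $Y\in\mathcal E$ by (2.5), and $\operatorname{Hom}(YX,X)\ne0$. So (2.4) forces $Y\cong\mathbf 1$. Now apply Theorem 3.3 to $\langle X\rangle$. ∎

### Closedness and accumulation points

Let $X_k$ be simple objects of UBCs $\mathcal C_k$, with $d(X_k)\to x<\infty$. Fix a free ultrafilter $\mathfrak u$ on $\mathbb N$ and form the ultraproduct category. Its objects are the sequences $(Y_k)$, $Y_k\in\mathcal C_k$, with $\sup_kd(Y_k)<\infty$. Its morphisms are the bounded sequences of morphisms, modulo those whose norms tend to $0$ along $\mathfrak u$.

This is a C\*-tensor category with simple unit, direct sums and a unitary braiding. It has subobjects, because projections lift to sequences of projections by functional calculus. It has conjugates, because the norms $\|R_{Y_k}\|=\|\bar R_{Y_k}\|=d(Y_k)^{1/2}$ are bounded. So it is a UBC.

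The object $X=(X_k)$ is simple. For a simple object, every solution of the conjugate equations satisfies $\|R\|\,\|\bar R\|=d$. Hence $d(X)=x$, and $\Sigma$ is closed.

Now suppose that $d(X_k)\ne x$ for all $k$. We claim that $X$ does not have finite depth. Otherwise let $Y^1,\dots,Y^q$ be the simple objects of $\langle X\bar X\rangle$, and write
$$X\bar XY^a\cong\bigoplus_bM_{ab}Y^b,\qquad M_{ab}\in\mathbb Z_{\ge0}.$$
These finitely many isomorphisms are represented by invertible morphisms for $\mathfrak u$-almost all $k$. For almost all $k$, therefore, $(d(Y^a_k))_a$ is a strictly positive eigenvector of $M$ with eigenvalue $d(X_k)^2$. Such an eigenvalue is the spectral radius of $M$. The same reasoning applies to $x^2$. Thus $d(X_k)=x$ for almost all $k$, a contradiction.

By Lemma 5.1, $x\in\bigcup_{n\ge2}n\Sigma$.

Conversely, $\Sigma$ is closed under multiplication, by taking Deligne products. For $n\ge2$, the vector representation in the unitary modular category $SU(n)_k$ [We] has dimension
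$$\frac{\sin(n\pi/(n+k))}{\sin(\pi/(n+k))}.$$
This is less than $n$ and tends to $n$ as $k\to\infty$. So $n\Sigma\subset\Sigma'$. This proves part 2, and Lemma 5.1 gives part 4.

### Well-ordering

Each $x\in\Sigma$ is the Perron–Frobenius eigenvalue of a nonnegative integer matrix, by part 1. So $x$ is the largest absolute value of its Galois conjugates.

We use Loxton's theorem [Lox]: a cyclotomic integer whose conjugates all have absolute value at most $M$ is a sum of at most $N(M)$ roots of unity. The following equidistribution argument is of a standard kind, and we claim no novelty for it.

Suppose that $x_1>x_2>\cdots$ lie in $\Sigma$. After passing to a subsequence, $x_k=\phi(z_k)$, where $z_k$ is a torsion point of a fixed torus $\mathbb T^N$ and $\phi$ is the sum of the coordinates. By a diagonal argument, we may assume that for each character $\psi$ of $\mathbb T^N$ the order of $\psi(z_k)$ is either bounded or tends to infinity.

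The characters of the first kind form a subgroup $\Lambda\subset\mathbb Z^N$ with torsion-free quotient. So there is a splitting $\mathbb T^N\cong\mathbb T^a\times\mathbb T^b$ in which $\Lambda$ consists of the characters trivial on $\mathbb T^b$. The first component of $z_k$ has bounded order. Passing to a further subsequence, we may assume that it is constant. Let $O$ be its Galois orbit.

Let $\nu_k$ be the uniform probability measure on the Galois orbit of $z_k$. It is supported in $O\times\mathbb T^b$. Let $\nu$ be the product of the uniform measure on $O$ and Haar measure on $\mathbb T^b$.

For $\psi\in\Lambda$ we have $\int\psi\,d\nu_k=\int\psi\,d\nu$. For $\psi\notin\Lambda$ we have $\int\psi\,d\nu=0$, while $\int\psi\,d\nu_k$ is the mean of the primitive roots of unity of some order $q_k\to\infty$. This mean has modulus at most $1/\varphi(q_k)\to0$, where $\varphi$ is Euler's function. So $\nu_k\to\nu$ weakly.

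Since $x_k=\max_{\operatorname{supp}\nu_k}|\phi|$, we obtain
$$x_1\le\max_{O\times\mathbb T^b}|\phi|\le\liminf_kx_k<x_1,$$
a contradiction. Thus $\Sigma$ is well ordered.

The union in part 2 is locally finite. By induction, the $k$-th derived set is therefore
$$\Sigma^{(k)}=\bigcup_{n_1,\dots,n_k\ge2}n_1\cdots n_k\Sigma,$$
and its least element is $2^k$. Being closed and well ordered, $\Sigma$ is homeomorphic to its order type $\alpha$. Since $\Sigma^{(k)}\ne\emptyset$, we have $\alpha>\omega^k$ for all $k$. Since $\bigcap_k\Sigma^{(k)}=\emptyset$, we have $\alpha\le\omega^\omega$. This proves part 3. ∎

## 6. Conformal subnets

A *connected commutative Q-system* in a UBC is an associative unital algebra $(A,m,i)$ with $\dim\operatorname{Hom}(\mathbf 1,A)=1$ and
$$mm^*=1_A,\qquad(m\otimes1_A)(1_A\otimes m^*)=m^*m,\qquad m\,c_{A,A}=m.$$
With this normalization $i^*i=d(A)$. The object $A$ is self-conjugate.

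In the symmetric case $A$ is the algebra of functions on a set of $d(A)$ points, and among more than $d(A)$ points of that set two must coincide. The next theorem is a braided version of this pigeonhole principle.

**Theorem 6.1.** *Let $A$ be a connected commutative Q-system in a UBC, with $d(A)=\mu$. Then every simple object of $\langle A\rangle$ is a summand of $A^{\lfloor\mu\rfloor}$.*

*Proof.* Let $W\in\langle A\rangle$ be simple, and let $n$ be minimal with $W\prec A^n$. Since $\mathbf 1\prec A$, it suffices to show that $n\le\mu$. We may assume $n\ge2$.

For $1\le j\le n$, let $L_j:A\,A^n\to A^n$ multiply the extra copy of $A$ into the $j$-th factor:
$$L_j=(1_{A^{j-1}}\otimes m\otimes1_{A^{n-j}})(c_{A,A^{j-1}}\otimes1_{A^{n-j+1}}).$$
Then
$$L_jL_j^*=1,\qquad L_j(i\otimes1_{A^n})=1.\tag{6.1}$$

We claim that $L_jL_k^*$ factors through $A^{n-1}$ when $j<k$. Put $B=A^{k-j-1}$. The hexagon identity gives $L_jL_k^*=1_{A^{j-1}}\otimes T\otimes1_{A^{n-k}}$, where
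$$T=(m\otimes1_{BA})(c_{A,AB}^*\otimes1_A)(1_{AB}\otimes m^*).$$
We have $c_{A,AB}^*=(c_{A,A}^*\otimes1_B)(1_A\otimes c_{A,B}^*)$ and $m\,c_{A,A}^*=m$. Naturality of the braiding gives
$$(c_{A,B}^*\otimes1_A)(1_B\otimes m^*)=(1_A\otimes c_{A,B})(m^*\otimes1_B)\,c_{A,B}^*.$$
Substituting these identities and using $(m\otimes1_A)(1_A\otimes m^*)=m^*m$, we find
$$T=(1_A\otimes c_{A,B})(m^*m\otimes1_B)(1_A\otimes c_{A,B}^*).$$
So $T\in\operatorname{End}(ABA)$ factors through $AB$, which proves the claim.

Let $v:W\to A^n$ be an isometry. Since $\operatorname{Hom}(W,A^{n-1})=0$, the claim gives $v^*L_jL_k^*v=0$ for $j\ne k$. By (6.1), the vectors $L_1^*v,\dots,L_n^*v$ are therefore orthonormal in the Hilbert space $\operatorname{Hom}(W,A^{n+1})$.

The vector $(i\otimes1_{A^n})v$ has squared norm $\mu$. By (6.1), its inner product with each $L_j^*v$ equals 1. Bessel's inequality gives $n\le\mu$. ∎

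### Proof of Theorem C

A finite index inclusion $\mathcal A\subset\mathcal B$ is irreducible [DLR, Corollary 2.7]. By [LRe], its dual canonical endomorphism is a connected commutative Q-system $A$ in the UBC of finite index sectors of $\mathcal A$, with $d(A)=\mu$. Local and global intertwiners coincide [GL]. So the even vertices of the principal graph of $\mathcal A(I)\subset\mathcal B(I)$ are the simple objects of $\langle A\rangle$, and the summands of $A^n$ are the even vertices of depth at most $2n$.

**Part 1** now follows from Theorem 6.1.

**Part 2.** Simple objects have dimension at least 1. So by Theorem 6.1 there are at most $\mu^{\lfloor\mu\rfloor}$ even vertices. The principal graph is finite, so its squared norm is $\mu$. In particular at most $\mu$ edges meet each vertex.

For $\mu\le M$ the graph is therefore connected with at most $M^{M+1}$ edges. There are finitely many such graphs, and each determines $\mu$.

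**Part 3.** Embed the fusion UBC $\langle A\rangle$ in its Drinfeld center $\mathcal M$. There $A$ is a connected étale algebra. The category $\mathcal M_A$ of $A$-modules is a fusion category of Frobenius–Perron dimension $\dim\mathcal M/\mu$. The local modules form a full fusion subcategory $\mathcal M_A^0$ of Frobenius–Perron dimension $\dim\mathcal M/\mu^2$ [DMNO, §3]. Hence
$$\mu=\frac{\sum_{Z\in\operatorname{Irr}\mathcal M_A}\operatorname{FPdim}(Z)^2}{\sum_{Z\in\operatorname{Irr}\mathcal M_A^0}\operatorname{FPdim}(Z)^2}.$$
The number $\mu=d(A)$ and all the $\operatorname{FPdim}(Z)$ are real cyclotomic integers [ENO], so they are totally real. After applying a Galois automorphism, every term in the two sums is still positive. The numerator contains all the terms of the denominator. So every conjugate of $\mu$ is at least 1.

**Part 4.** The values up to $3+\sqrt3$ are determined in [CKL], and $5$ is realized by a cyclic permutation orbifold.

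By the classification of standard invariants [JMS, AMP], an irreducible finite depth subfactor with index in $(3+\sqrt3,\,21/4]$ has index
$$\tfrac{5+\sqrt{21}}2,\qquad5,\qquad\xi=5.0489\ldots,\qquad\text{or}\qquad3+\sqrt5,$$
where $\xi$ has minimal polynomial $t^3-6t^2+5t-1$. By part 1, this classification applies. Each of these numbers other than $5$ has a conjugate in $(0,1)$, so part 3 excludes it. ∎

## 7. Scope of the results

Unitarity of the braiding is necessary. For $0<q<1$, the C\*-tensor category $\operatorname{Rep}SU_q(2)$ has a non-unitary braiding and a simple object of dimension $q+q^{-1}$, which can be any number greater than 2.

Finite generation is necessary in Theorem A, as an infinite Deligne product of Fibonacci categories shows. Theorems B and C need no such hypothesis.

We do not claim that every element of $\Sigma$ is attained by a sector of a conformal net. By Theorem B(1), this would follow if every unitary modular category were realized by a net.

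## References

[AMP] Afzaly, Morrison, Penneys, *The classification of subfactors with index at most $5\frac14$*, Mem. Amer. Math. Soc. 284 (2023); arXiv:1509.00038.

[Bi] Bischoff, *Generalized orbifold construction for conformal nets*, Rev. Math. Phys. 29 (2017); arXiv:1608.00253.

[CKL] Carpi, Kawahigashi, Longo, *On the Jones index values for conformal subnets*, Lett. Math. Phys. 92 (2010); arXiv:1002.3710.

[CMS] Calegari, Morrison, Snyder, *Cyclotomic integers, fusion categories, and subfactors*, Comm. Math. Phys. 303 (2011).

[DLR] D'Antoni, Longo, Rădulescu, *Conformal nets, maximal temperature and models from free probability*, J. Operator Theory 45 (2001).

[DMNO] Davydov, Müger, Nikshych, Ostrik, *The Witt group of non-degenerate braided fusion categories*, J. Reine Angew. Math. 677 (2013).

[DR] Doplicher, Roberts, *A new duality theory for compact groups*, Invent. Math. 98 (1989).

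[EGNO] Etingof, Gelaki, Nikshych, Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.

[ENO] Etingof, Nikshych, Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).

[FK] Fröhlich, Kerler, *Quantum Groups, Quantum Categories and Quantum Field Theory*, Lecture Notes in Math. 1542, Springer, 1993.

[FRS] Fredenhagen, Rehren, Schroer, *Superselection sectors with braid group statistics and exchange algebras I*, Comm. Math. Phys. 125 (1989).

[GL] Guido, Longo, *The conformal spin and statistics theorem*, Comm. Math. Phys. 181 (1996).

[JMS] Jones, Morrison, Snyder, *The classification of subfactors of index at most 5*, Bull. Amer. Math. Soc. 51 (2014).

[Jo] Jones, *Index for subfactors*, Invent. Math. 72 (1983).

[KLM] Kawahigashi, Longo, Müger, *Multi-interval subfactors and modularity of representations in conformal field theory*, Comm. Math. Phys. 219 (2001).

[Lo1] Longo, *Index of subfactors and statistics of quantum fields I*, Comm. Math. Phys. 126 (1989).

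[Lo2] Longo, *Minimal index and braided subfactors*, J. Funct. Anal. 109 (1992).

[Lox] Loxton, *On the maximum modulus of cyclotomic integers*, Acta Arith. 22 (1972).

[LRe] Longo, Rehren, *Nets of subfactors*, Rev. Math. Phys. 7 (1995).

[LRo] Longo, Roberts, *A theory of dimension*, K-Theory 11 (1997).

[Mü1] Müger, *Galois theory for braided tensor categories and the modular closure*, Adv. Math. 150 (2000); arXiv:math/9812040.

[Mü2] Müger, *From subfactors to categories and topology II*, J. Pure Appl. Algebra 180 (2003).

[Mü3] Müger, *On the structure of modular categories*, Proc. London Math. Soc. 87 (2003).

[NY1] Neshveyev, Yamashita, *Drinfeld center and representation theory for monoidal categories*, Comm. Math. Phys. 345 (2016); arXiv:1501.07390.

[NY2] Neshveyev, Yamashita, *Poisson boundaries of monoidal categories*, Ann. Sci. Éc. Norm. Supér. 50 (2017); arXiv:1405.6572.

[PV] Popa, Vaes, *Representation theory for subfactors, λ-lattices and C\*-tensor categories*, Comm. Math. Phys. 340 (2015).

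[Re] Rehren, *On the range of the index of subfactors*, J. Funct. Anal. 134 (1995).

[We] Wenzl, *C\* tensor categories from quantum groups*, J. Amer. Math. Soc. 11 (1998).
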